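# Graph-codes: the polynomial dichotomy and a reduction of Alon's problem to $K_4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $H$-code is a family of graphs on $[n]$ no two of which have a copy of $H$ as their symmetric difference. Alon asked whether $H$-codes have density $o(1)$ whenever $H$ has an even number of edges. We prove that the largest density is polynomially small if $H$ is even-decomposable, and is $n^{-o(1)}$ otherwise. The first statement, previously known for linear codes, answers Alon's question for all $K_4$-free graphs and for almost all graphs. The second proves a conjecture of Versteegen. We also show that Alon's question for all graphs is equivalent to the single case $H=K_4$, which remains open. Our codes come from a classification of the colour patterns that can be avoided with $n^{o(1)}$ colours. This classification also proves a conjecture of Conlon, Fox, Lee and Sudakov on the Erdős–Gyárfás function of hypergraphs.

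## 1. Introduction

Identify graphs on $[n]$ with vectors in $\mathbb F_2^{\binom{[n]}2}$, so that addition is symmetric difference. Let $H$ be a graph with at least one edge. A *copy* of $H$ is the image of its edge set under an injection $V(H)\to[n]$. A family $A$ of graphs is an *$H$-code* if $x+y$ is never a copy of $H$ for $x,y\in A$. Let $d_H(n)$ be the largest density of an $H$-code.

If $e(H)$ is odd, the graphs with an even number of edges form an $H$-code of density $1/2$. Alon [1] asked whether parity is the only obstruction.

> **Alon's problem.** Is $d_H(n)=o(1)$ whenever $e(H)$ is even?

Questions of this kind go back to the discussion of the density polynomial Hales–Jewett conjecture in [12]. De Rancourt, Dodos and Tyros [9] proved that extremal $H$-codes are Fourier uniform when $e(H)$ is even. They single out the case $H=K_4$ as arguably the simplest open problem on graph-codes (their Problem 1.3), and the general case as a far-reaching extension of it (their Problem 1.4).

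There is a companion colouring problem. A copy of $H$ in an edge-coloured $K_n$ is *even-chromatic* if every colour appears on an even number of its edges. The *odd Ramsey number* $r_H(n)$ is the least number of colours in a colouring with no even-chromatic copy of $H$.

### Previous results

For arbitrary codes, Alon [1] proved $d_H(n)=O(1/n)$ when $H$ consists of two copies of a graph glued along an independent set. Conlon, Lee and Versteegen [8] extended this to positive graphs, which conjecturally form the same class. The order of $d_H(n)$ is known for stars and matchings [1] and for complete bipartite graphs [4].

More was known for linear codes. A graph is *even-decomposable* if its vertex set can be partitioned into independent sets $I_1,\dots,I_t$, called *layers*, so that each $I_j$ sends an even number of edges to $I_{j+1}\cup\dots\cup I_t$. Versteegen [16] proved that linear $H$-codes have density $O(1/\log n)$ whenever $e(H)$ is even. For even-decomposable $H$, he proved that linear $H$-codes have density $n^{-\Omega(1)}$ and that $r_H(n)=n^{\Omega(1)}$.

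Versteegen conjectured that $r_H(n)=n^{\Omega(1)}$ *only* when $H$ is even-decomposable; see also [14]. The bound $r_H(n)=n^{o(1)}$ was proved for $K_4$ [5], for $K_5$ [3, 11], for $K_8$ [17], and very recently for all cliques [18].

### New results on codes

The definitions of $H$-codes, $d_H$ and $r_H$ apply equally to $k$-uniform hypergraphs, or *$k$-graphs*, for any fixed $k\ge2$.

Suppose that distinct vertices $b,c$ of a $k$-graph lie in no common edge. To *fold* them is to identify them and then cancel repeated edges in pairs. A $k$-graph is *foldable* if some sequence of folds leaves it with no edges. For example, a triangle with a pendant edge folds to a path with two edges, which folds to an edgeless graph.

**Theorem 1.** *Let $H$ be a $k$-graph with $h$ vertices and at least one edge.*

*(a) If $H$ is foldable, then $d_H(n)\le (h^2/n)^{2^{-h}}$ and $r_H(n)=n^{\Omega(1)}$.*

*(b) If $H$ is not foldable, then $r_H(n)=n^{o(1)}$, and there are linear $H$-codes of density $n^{-o(1)}$.*

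*(c) A graph is foldable if and only if it is even-decomposable.*

Parts (b) and (c) prove Versteegen's conjecture.

Janzer and Yip [14] showed that every $K_4$-free graph with an even number of edges is even-decomposable. They also showed this for all but an $e^{-\Omega(h^2)}$ proportion of the graphs on $[h]$ with an even number of edges. By parts (a) and (c), **Alon's problem has an affirmative answer, with a polynomial bound, for all of these graphs.**

All remaining cases reduce to one.

**Theorem 2.** *Let $H$ be a graph with $h$ vertices and a positive even number of edges. For all $m\ge4$ and $n\ge h$,*
$$d_H(n)\le d_{K_4}(m)+m^4\,(h^2/n)^{2^{-h}}.$$
*In particular, if $d_{K_4}(n)=o(1)$, then $d_H(n)=o(1)$ for every such $H$.*

Thus Problems 1.3 and 1.4 of [9] are equivalent. We do not settle the case $H=K_4$, so Alon's problem remains open for the graphs that are not even-decomposable. By Theorem 1(b), no polynomial bound holds for any of them.

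### New results on colourings

A *pattern* with $s$ classes is a sequence $P=(E_1,\dots,E_s)$ of nonempty $k$-graphs on a common finite vertex set $V$. The classes need not be disjoint. A colouring of $\binom{[n]}k$ *contains* $P$ if some injection $V\to[n]$ makes each $E_i$ monochromatic. Different classes may receive the same colour.

A map $\phi:V\to W$ between finite sets is *proper* for a $k$-graph, or for a pattern, if it is injective on every edge. Write $\phi(E)=\{\phi(e):e\in E\}$. We define *collapsible* patterns recursively:

- The pattern with no classes is collapsible.
- For $s\ge1$, the pattern $(E_1,\dots,E_s)$ is collapsible if there are a proper map $\phi$ and an index $j$ such that $\phi(E_j)$ is a single edge and $(\phi(E_i))_{i\ne j}$ is collapsible.

**Theorem 3.** *Fix $k\ge2$.*

*(a) For every fixed $s$, there is a colouring of $\binom{[n]}k$ with $n^{o(1)}$ colours such that every pattern with at most $s$ classes that it contains is collapsible. There is no restriction on the number of vertices of the pattern.*

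*(b) For every collapsible pattern $P$ there is $c>0$ such that, for large $n$, every colouring of $\binom{[n]}k$ with at most $n^c$ colours contains $P$.*

Besides Theorem 1(b), this determines two thresholds in generalized Ramsey theory. Let $f_k(n,p,q)$ be the least number of colours in a colouring of $\binom{[n]}k$ in which every $p$ vertices span at least $q$ colours.

**Corollary 4.**

*(a) For all fixed $p>k\ge2$, we have $f_k\big(n,p,\binom{p-1}{k-1}\big)=n^{o(1)}$.*

*(b) For every fixed $s$, there is an edge-colouring of $K_n$ with $n^{o(1)}$ colours in which the union of any $s$ colour classes has chromatic number at most $s+1$.*

Part (a) was conjectured by Conlon, Fox, Lee and Sudakov [6, 7]; see [13, Conjecture 1.15]. It is sharp, since they showed that $f_k\big(n,p,\binom{p-1}{k-1}+1\big)=n^{\Omega(1)}$. It was known for $k=2$ [6], for $k=3$ and $p\le5$ [7], and for $p=k+1$ [13].

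Part (b) concerns the chromatic version of the Erdős–Gyárfás problem introduced in [7]. The general bound obtained there, with $2^{6\sqrt{\log n}}$ colours, is $2^{3\sqrt{s\log s}}$. The value $s+1$ is best possible, because $f_2(n,s+1,s+1)=n^{\Omega(1)}$ for $s\ge2$ [10].

All proofs below are self-contained. We have not optimized the rates, and in the previously known special cases the earlier rates are better than ours.

## 2. Folding

For a $k$-graph $H$ on $V$ and any map $\phi:V\to W$, put
$$\phi_*H=\sum_{e\in H,\ |\phi(e)|=k}\phi(e)\ \in\ \mathbb F_2^{\binom Wk}.$$
The map $\phi_*$ is linear, and $(\psi\circ\phi)_*=\psi_*\phi_*$. Folding $b$ and $c$ means applying $\phi_*$ for the map $\phi$ that identifies them. We use three elementary facts.

**(F1)** Folds preserve the parity of the number of edges.

**(F2)** Isolated vertices affect neither foldability nor collapsibility. For foldability, note that folding an isolated vertex into another vertex merely deletes it. For collapsibility, restrict or extend the proper map.

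**(F3)** A proper map $\phi$ is a sequence of identifications of pairs lying in no common edge, followed by an injection. Indeed, if $\phi(b)=\phi(c)$ and $b\neq c$, then $b,c$ lie in no common edge, and after they are identified the induced map is still proper. In particular, if $\phi$ is proper for $H$ and $\phi_*H$ is foldable, then $H$ is foldable.

**Proof of Theorem 1(c).** Suppose that $H$ has an even decomposition $I_1,\dots,I_t$. We show by induction on $t$ that $H$ folds to a single vertex. This is clear for $t=1$.

For $t>1$, the graph $H-I_1$ folds to a single vertex by induction. The same folds are legal in $H$, and they leave $I_1$ independent. Perform them, and then fold $I_1$ to a single vertex. Two vertices remain. Since $e(H)$ is even, they are nonadjacent by (F1), so they too can be folded.

Conversely, edgeless graphs are even-decomposable. It therefore suffices to prove the following: if folding $b,c$ into a vertex $u$ turns $H$ into an even-decomposable graph $H'$, then $H$ is even-decomposable.

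In each layer of an even decomposition of $H'$, an even number of vertices have an odd number of neighbours in later layers. By splitting layers, we may assume that each layer is either a single vertex, or a nonadjacent pair of vertices which both have an odd number of later neighbours.

Replace $u$ by $b$ and $c$ within its layer. Any other vertex is adjacent to $u$ in $H'$ exactly when it is adjacent to exactly one of $b,c$ in $H$. So the parity of the number of edges between any two layers is unchanged. We obtain an even decomposition of $H$ unless the new layer fails to be independent. This happens only if the old layer was $\{u,w\}$ and $w$ is adjacent to both $b$ and $c$.

In that case, let $R$ be the union of the later layers. The vertex $w$ has an odd number of neighbours in $R$, and so does exactly one of $b,c$, say $b$. Replace the layer by the three layers $\{b\},\{w\},\{c\}$, in this order. Each of these vertices now has an even number of later neighbours. ∎

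## 3. Upper bounds for arbitrary codes

Let $\omega,u,v$ be independent random variables, with $u$ and $v$ identically distributed. If $f$ and $g$ take values in $[0,1]$, then
$$\mathbb E\, f(\omega,u)g(\omega,v)\ \ge\ \big(\mathbb E\, f(\omega,u)g(\omega,u)\big)^2. \tag{1}$$
Indeed, for fixed $\omega$, both $\mathbb E_u f$ and $\mathbb E_u g$ are at least $\mathbb E_u fg$. Multiply these two inequalities and apply Cauchy–Schwarz in $\omega$.

For $A\subseteq\mathbb F_2^{\binom{[n]}k}$ and a $k$-graph $H$, define
$$p_A(H)=\mathbb P\big(x\in A\text{ and }x+\phi_*H\in A\big).$$
Here $x$ is a uniformly random $k$-graph on $[n]$, and $\phi:V(H)\to[n]$ is an independent uniformly random map.

If $H$ has no edges, then $p_A(H)$ is the density of $A$. If $A$ is an $H$-code and $H$ has $h$ vertices, then only non-injective maps contribute, so
$$p_A(H)\le h^2/n. \tag{2}$$

**Lemma 5.** *If $H'$ is obtained from $H$ by one fold, then $p_A(H)\ge p_A(H')^2$ for every $A$.*

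*Proof.* Let $b,c$ be the folded vertices. Write $H=F+F'$, where $F'$ consists of the edges containing $c$. No edge of $F$ contains $c$, and no edge of $F'$ contains $b$. For each fixed $\phi$, the substitution $x\mapsto x+\phi_*F$ gives
$$\mathbb E_x\,1_A(x)\,1_A(x+\phi_*H)=\mathbb E_x\,1_A(x+\phi_*F)\,1_A(x+\phi_*F').$$

Let $\omega$ consist of $x$ and the values of $\phi$ outside $\{b,c\}$. On the right, the first factor has the form $f(\omega,\phi(b))$ and the second has the form $g(\omega,\phi(c))$. Averaging with $\phi(b)$ and $\phi(c)$ independent gives $p_A(H)$. Averaging with $\phi(b)=\phi(c)$ gives $p_A(H')$. Now apply (1). ∎

**Proof of the density bound in Theorem 1(a).** Let $A$ be an $H$-code of density $\delta$. Fewer than $h$ folds turn $H$ into an edgeless $k$-graph. By Lemma 5 and (2),
$$\delta^{2^h}\le p_A(H)\le h^2/n. \qquad ∎$$

**Proof of Theorem 2.** Put $\varepsilon=(h^2/n)^{2^{-h}}$. We may assume that $m^4\varepsilon<1$, which implies $n>h^2m^4$. Let $A$ be an $H$-code of density $\delta$.

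Fold nonadjacent pairs of $H$ for as long as possible. The process ends with a complete graph $K_r$, and $\binom r2$ is even by (F1). If $r=1$, then $H$ is foldable and $\delta\le\varepsilon$. Otherwise $r=4t+z$ with $t\ge1$ and $z\in\{0,1\}$.

By Lemma 5 and (2), we have $p_A(K_r)\le\varepsilon$. Let $\rho$ be the probability that $x$ and $x+Q$ both lie in $A$, where $x$ is a uniform graph and $Q$ is an independent uniform copy of $K_r$. A random map $[r]\to[n]$ is injective with probability at least $1/2$, so
$$\rho\le2\varepsilon.$$

Write $K(U)$ for the complete graph on a set $U$. Choose, uniformly at random, pairwise disjoint sets $B_1,\dots,B_m,Z\subseteq[n]$ with $|B_i|=t$ and $|Z|=z$. Define a linear map $\Lambda:\mathbb F_2^{\binom{[m]}2}\to\mathbb F_2^{\binom{[n]}2}$ by its values on single edges:
$$\Lambda(ij)=K(B_i\cup B_j\cup Z).$$

Let $S\subseteq[m]$ have four elements. In the sum $\Lambda(K(S))$, an edge between $B_i$ and $B_j$ is counted once for distinct $i,j\in S$. An edge inside $B_i\cup Z$ is counted three times for $i\in S$. There is no edge inside $Z$. Hence
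$$\Lambda(K(S))=K\Big(Z\cup\bigcup_{i\in S}B_i\Big),$$
which is a uniformly random copy of $K_r$.

Take $x$ uniform and independent of $\Lambda$, and put $A'=\{y: x+\Lambda y\in A\}$. Let $N$ be the number of unordered pairs in $A'$ whose sum is a copy of $K_4$. Deleting one member of each such pair leaves a $K_4$-code, so
$$|A'|\le 2^{\binom m2}d_{K_4}(m)+N.$$
We also have
$$\mathbb E|A'|=2^{\binom m2}\delta,\qquad \mathbb EN=\tfrac12\,2^{\binom m2}\binom m4\rho .$$
Taking expectations gives $\delta\le d_{K_4}(m)+\binom m4\varepsilon$, as required.

For the last assertion of the theorem, let $n\to\infty$ and then $m\to\infty$. ∎

## 4. Colourings that contain only collapsible patterns

As in the colourings of Mubayi [15] and of Conlon, Fox, Lee and Sudakov [6], we treat vertices as words. The colour of an edge records one short projection exactly, and records the colours of other projections recursively.

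The new point is the choice of the exactly recorded projection. We need that, among any $s$ colours, one has chosen a projection that is proper for all $s$ of them. The next lemma provides such a choice. In the application, $K$ is the set of coordinates, and $L$ is the set of coordinates in which two vertices of a given edge agree.

**Lemma 6.** *For all integers $s,D\ge1$, there is a finite set $K$ and an assignment of an $s$-element set $M(L)\subseteq K$ to each $L\subseteq K$ with $|L|\le D$, with the following property. For any such sets $L_1,\dots,L_{s'}$ with $1\le s'\le s$, there is an index $j$ such that*
$$M(L_j)\not\subseteq L_i\quad\text{for every } i\in[s'].$$

*Proof.* Let $K_1$ be a set of $D^s+1$ elements, called *atoms*. For $1\le t<s$, let $K_{t+1}$ consist of new symbols $\langle t,X\rangle$, one for each $X\subseteq K_t$ with $|X|\le D$. Let $K$ be the disjoint union of $K_1,\dots,K_s$.

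Define the set of atoms of each element of $K$ recursively:
$$\operatorname{at}(a)=\{a\}\quad(a\in K_1),\qquad \operatorname{at}(\langle t,X\rangle)=\bigcup_{z\in X}\operatorname{at}(z).$$
An element of $K_t$ has at most $D^{t-1}$ atoms. So if $|L|\le D$, the elements of $L$ have at most $D^s$ atoms in total. Choose $\alpha(L)\in K_1$ that is not an atom of any element of $L$, and put
$$M(L)=\{\alpha(L)\}\cup\{\langle t,L\cap K_t\rangle:1\le t<s\}.$$

Suppose that for every $j$ there is an $i$ with $M(L_j)\subseteq L_i$. Following these containments, we find among the given sets a cycle $L^0,L^1,\dots,L^\ell=L^0$ with $1\le\ell\le s$ and $M(L^{t-1})\subseteq L^t$ for $1\le t\le\ell$.

We claim that, for $1\le t\le\ell$, some element of $L^t\cap K_t$ has $\alpha(L^0)$ as an atom. For $t=1$ this holds because $\alpha(L^0)\in L^1$. If it holds for some $t<\ell$, then $\alpha(L^0)$ is an atom of
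$$\langle t,L^t\cap K_t\rangle\in M(L^t)\cap K_{t+1}\subseteq L^{t+1}\cap K_{t+1},$$
so it holds for $t+1$.

At $t=\ell$, the claim says that $\alpha(L^0)$ is an atom of an element of $L^0$. This contradicts its choice. ∎

Lemma 6 was suggested by the digraphs of large girth in which every small set is dominated, constructed in [2] from a theorem of Haight. Allowing $M(L)$ to have several elements is what makes the direct construction possible.

**Proof of Theorem 3(a).** Call a colouring *$s$-good* if every sequence of at most $s$ nonempty monochromatic $k$-graphs is collapsible. Giving all edges different colours is $s$-good. Let $R_s(n)$ be the least number of colours in an $s$-good colouring of $\binom{[n]}k$. By (F2), it suffices to prove that $R_s(n)=n^{o(1)}$. We use induction on $s$, starting from $R_0(n)=1$.

*The construction.* Let $s\ge1$ and fix an integer $d\ge1$. Apply Lemma 6 with $D=d\binom k2$. The resulting set $K$ does not depend on $n$.

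Let $q$ be a power of $2$ with $n^{1/d}\le q<2n^{1/d}$. For large $n$ we may regard $K$ as a subset of $\mathbb F_q$. Identify the $n$ vertices with distinct polynomials over $\mathbb F_q$ of degree less than $d$. For a $k$-set $e$ of vertices, put
$$L(e)=\{z\in K: u(z)=v(z)\text{ for some distinct }u,v\in e\}.$$
Two distinct vertices agree at fewer than $d$ points, so $|L(e)|\le D$.

For each $T\in\binom Ks$, fix an ordering of $T$ and define
$$\pi_T(u)=(u(z))_{z\in T}\in\mathbb F_q^s.$$
If $T\not\subseteq L(e)$, then $\pi_T$ is injective on $e$. By Lemma 6 with $s'=1$, this applies in particular to $T=M(L(e))$.

Let $\chi'$ be an $(s-1)$-good colouring of the $k$-subsets of $\mathbb F_q^s$ with $R_{s-1}(q^s)$ colours. The colour $\chi(e)$ consists of the following data:

1. the set $L(e)$;
2. the $k$-set $\pi_{M(L(e))}(e)$;
3. the colour $\chi'(\pi_T(e))$, for each $T\in\binom Ks$ with $T\not\subseteq L(e)$.

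*The colouring is $s$-good.* Let $E_1,\dots,E_{s'}$ be nonempty and monochromatic under $\chi$, where $1\le s'\le s$. By item 1, the set $L(e)$ takes a constant value $L_i$ on $E_i$. Choose $j$ as in Lemma 6, and put $T=M(L_j)$.

Then $T\not\subseteq L_i$ for every $i$, so $\pi_T$ is proper for the whole pattern. By item 2, the image $\pi_T(E_j)$ is a single edge. By item 3, every $\pi_T(E_i)$ is monochromatic under $\chi'$. Since $\chi'$ is $(s-1)$-good, the pattern $(\pi_T(E_i))_{i\ne j}$ is collapsible. Hence $(E_1,\dots,E_{s'})$ is collapsible.

*The number of colours.* Counting the possibilities for the three items gives
$$R_s(n)\le 2^{|K|}\,q^{sk}\,R_{s-1}(q^s)^{\binom{|K|}s}.$$
For fixed $d$, the number $|K|$ is constant, and $R_{s-1}(q^s)=n^{o(1)}$ by induction. Therefore
$$\limsup_{n\to\infty}\frac{\log R_s(n)}{\log n}\le\frac{sk}d.$$
Since $d$ was arbitrary, $R_s(n)=n^{o(1)}$. ∎

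**Proof of Theorem 3(b).** Let $\chi$ be a colouring of $\binom{[n]}k$ with $r$ colours. Extend it by giving all sets of size less than $k$ one additional colour. For a pattern $P=(E_1,\dots,E_s)$ on $V$, let $t(P)$ be the probability, over a uniformly random map $\psi:V\to[n]$, that $e\mapsto\chi(\psi(e))$ is constant on each $E_i$.

We claim that $t(P)\ge(r+1)^{-C}$ for collapsible $P$, where $C$ depends only on $P$. This suffices, because $\psi$ is non-injective with probability at most $|V|^2/n$. Thus $\chi$ contains $P$ whenever $(r+1)^C<n/|V|^2$.

The claim is trivial for $s=0$. Otherwise, let $\phi:V\to W$ and $j$ witness collapsibility, and put $P'=(\phi(E_i))_{i\ne j}$. The single edge $\phi(E_j)$ is always monochromatic. So, by pigeonhole, there are colours $\gamma_1,\dots,\gamma_s$ such that a random map $W\to[n]$ gives every edge of every $\phi(E_i)$ the colour $\gamma_i$ with probability at least $(r+1)^{-s}t(P')$.

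Keep these prescribed colours, and undo the identifications in (F3) one at a time. If $b,c$ lie in no common edge, the indicator that all edges receive their prescribed colours factors as
$$f(\omega,\psi(b))\,g(\omega,\psi(c)),$$
where $\omega$ records the other values of $\psi$. By (1), the probability with $b,c$ separate is at least the square of the probability with $b,c$ identified. Hence
$$t(P)\ge\big((r+1)^{-s}t(P')\big)^{2^{|V|}},$$
and the claim follows by induction on $s$. ∎

## 5. From colourings to codes

**Lemma 7.** *Let $(E_1,\dots,E_s)$ be collapsible, and let $F_i\subseteq E_i$ have even size for each $i$. Then $F_1+\dots+F_s$ is foldable.*

*Proof.* Put $H=F_1+\dots+F_s$, and use induction on $s$. If $s=0$, then $H$ has no edges. Otherwise, let $\phi$ and $j$ witness collapsibility.

Since $\phi$ is proper, each $\phi_*F_i$ is a subset of $\phi(E_i)$ of even size. In particular $\phi_*F_j=0$, because $\phi(E_j)$ is a single edge. So $\phi_*H=\sum_{i\ne j}\phi_*F_i$ is foldable by induction. The map $\phi$ is proper for $H$, so $H$ is foldable by (F3). ∎

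The following conversion is standard [1, 16].

**Lemma 8.** *Let $H$ have $m\ge1$ edges, and put $r=r_H(n)$. There is a linear $H$-code of density at least $1/(2r^{m-1})$.*

*Proof.* Take a colouring $\chi$ with colours in $[r]$ and no even-chromatic copy of $H$. Choose $\ell$ with $r^{m-1}<2^\ell\le2r^{m-1}$.

Choose $w_1,\dots,w_r\in\mathbb F_2^\ell$ in turn, so that none is a sum of at most $m-1$ earlier ones, the empty sum included. This is possible because at most $r^{m-1}$ vectors are excluded at each step. Then every nonempty sum of at most $m$ of the $w_i$ with distinct indices is nonzero.

In each copy of $H$, between $1$ and $m$ colours appear an odd number of times. So the linear map $x\mapsto\sum_{e\in x}w_{\chi(e)}$ is nonzero on every copy of $H$. Its kernel is an $H$-code of density at least $2^{-\ell}$. ∎

**Completion of the proof of Theorem 1.** If $H$ is foldable, then Lemma 8 and the density bound from Section 3 give $r_H(n)=n^{\Omega(1)}$. This completes (a).

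Suppose that $H$ is not foldable. Take the colouring of Theorem 3(a) with $s=e(H)$. An even-chromatic copy of $H$ would split into at most $s$ nonempty monochromatic classes of even size. These would form a collapsible pattern, so $H$ would be foldable by Lemma 7. Hence there is no such copy, and $r_H(n)=n^{o(1)}$. Lemma 8 now gives linear $H$-codes of density $n^{-o(1)}$, proving (b). ∎

## 6. The Erdős–Gyárfás thresholds

**Proof of Corollary 4(a).** We claim that if $(E_1,\dots,E_s)$ is a collapsible pattern on a nonempty set $V$, with union $E$, then
$$|E|-\binom{|V|-1}k\le s. \tag{3}$$

Consider identifying two vertices $b,c$ that lie in no common edge, this time keeping one copy of each repeated edge. Two edges merge only if they are $T\cup\{b\}$ and $T\cup\{c\}$ for a $(k-1)$-subset $T$ of $V\setminus\{b,c\}$. So the number of edges drops by at most
$$\binom{|V|-2}{k-1}=\binom{|V|-1}k-\binom{|V|-2}k.$$
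By (F3), the left side of (3) therefore does not decrease under a surjective proper map.

Inequality (3) is clear for $s=0$. For $s\ge1$, let $\phi:V\to W$ and $j$ witness collapsibility. By (F2), we may assume that $\phi$ is surjective. The set $\phi(E)$ is the union of one edge and a collapsible pattern with $s-1$ classes. By induction,
$$|E|-\binom{|V|-1}k\le|\phi(E)|-\binom{|W|-1}k\le1+(s-1).$$
This proves (3).

Now apply Theorem 3(a) with $s=\binom pk$. The colour classes on any $p$ vertices form a collapsible pattern. By (3), their number is at least
$$\binom pk-\binom{p-1}k=\binom{p-1}{k-1}. \qquad ∎$$

**Proof of Corollary 4(b).** By Theorem 3(a), it suffices to show that the union of a collapsible pattern of $s$ graphs has chromatic number at most $s+1$. This is clear for $s=0$.

For $s\ge1$, the map witnessing collapsibility is a graph homomorphism into the union of one edge and a collapsible pattern with $s-1$ classes. The union of that smaller pattern has chromatic number at most $s$ by induction. Adding one edge raises the chromatic number by at most one. ∎

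## References

1. N. Alon, *Graph-codes*, European J. Combin. 116 (2024), 103880.
2. Y. Anbalagan, H. Huang, S. Lovett, S. Norin, A. Vetta and H. Wu, *Large supports are required for well-supported Nash equilibria*, APPROX/RANDOM 2015.
3. P. Bennett, E. Heath and S. Zerbib, *Edge-coloring a graph $G$ so that every copy of a graph $H$ has an odd color class*, J. Graph Theory (2026).
4. N. H. Bshouty, *Sharp bounds for graph-codes avoiding complete bipartite differences*, arXiv:2610.35136.
5. A. Cameron and E. Heath, *New upper bounds for the Erdős–Gyárfás problem on generalized Ramsey numbers*, Combin. Probab. Comput. 32 (2023), 349–362.
6. D. Conlon, J. Fox, C. Lee and B. Sudakov, *The Erdős–Gyárfás problem on generalized Ramsey numbers*, Proc. London Math. Soc. 110 (2015), 1–18.
7. D. Conlon, J. Fox, C. Lee and B. Sudakov, *On the grid Ramsey problem and related questions*, arXiv:1405.6587.
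8. D. Conlon, J. Lee and L. Versteegen, *Around the positive graph conjecture*, arXiv:2404.17467.
9. N. de Rancourt, P. Dodos and K. Tyros, *Uniformity of extremal graph-codes*, arXiv:2602.03298.
10. P. Erdős and A. Gyárfás, *A variant of the classical Ramsey problem*, Combinatorica 17 (1997), 459–467.
11. G. Ge, Z. Xu and Y. Zhang, *A new variant of the Erdős–Gyárfás problem on $K_5$*, arXiv:2306.14682.
12. W. T. Gowers, *The first unknown case of polynomial DHJ*, blog post, 14 November 2009.
13. B. Janzer and O. Janzer, *On locally rainbow colourings*, arXiv:2304.12260.
14. O. Janzer and F. Yip, *The probability that a random graph is even-decomposable*, Random Structures Algorithms 67 (2025), e70034.
15. D. Mubayi, *Edge-coloring cliques with three colors on all 4-cliques*, Combinatorica 18 (1998), 293–296.
16. L. Versteegen, *Upper bounds for linear graph codes*, Random Structures Algorithms 66 (2025), e21263.
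17. F. Yip, *A variant of the Erdős–Gyárfás problem for $K_8$*, European J. Combin. 132 (2026), 104267.
18. Y. Zhang, *A subpolynomial bound for the odd-Ramsey numbers of cliques*, arXiv:2612.11800.
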